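\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}
\newcommand{\BA}{\mathbb A}\newcommand{\BC}{\mathbb C}\newcommand{\BF}{\mathbb F}
\newcommand{\BQ}{\mathbb Q}\newcommand{\BR}{\mathbb R}\newcommand{\BT}{\mathbb T}
\newcommand{\BZ}{\mathbb Z}\newcommand{\CC}{\mathcal C}\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}\newcommand{\CO}{\mathcal O}\newcommand{\CV}{\mathcal V}
\newcommand{\CW}{\mathcal W}\newcommand{\fkq}{\mathfrak q}
\newcommand{\ov}{\overline}\newcommand{\wt}{\widetilde}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}\newcommand{\U}{\mathrm U}
\newcommand{\Fil}{\mathrm{Fil}}\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\coker}{coker}
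\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Algebraic cycles and Selmer groups of rank one]{Algebraic cycles and Selmer groups of rank one\\ for Rankin--Selberg motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the tensor product, with root number $-1$, of the Galois representations of a modular form and of an orthogonal automorphic representation of $\GL_{2k}$. Under conditions on weights and ramification, we show that if a component of the $p$-adic logarithm is injective on the Bloch--Kato Selmer group, then this group is a line spanned by an algebraic cycle. We deduce that a Rankin--Selberg motive for $\GL_2\times\GL_n$ over an imaginary quadratic field, with suitable weights, root number $-1$, large residual image and $n\not\equiv2\bmod 4$, has infinitely many ring class twists whose Selmer group is a line spanned by an algebraic cycle. No non-vanishing of an $L$-derivative is assumed.
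\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Gross--Zagier \cite{GZ} and Kolyvagin \cite{Ko}, a simple central zero of the $L$-function of an elliptic curve over $\BQ$ produces a rational point which spans the Selmer group. This theorem has two well-known complements. The first is the converse theorem: a Selmer group of rank one is spanned by a rational point, cf.\ \cite{Sk,Zh} and the recent preprint \cite{OAI}. The second is that simple zeros occur in families of twists \cite{BFH}, so that every elliptic curve has infinitely many twists to which the theorem applies.

In higher dimension the role of the Gross--Zagier theorem is taken by the Arithmetic Gan--Gross--Prasad conjecture \cite[\S27]{GGP}. In the form given by Rapoport, Smithling and Zhang \cite[\S6.4]{RSZ}, it links three properties of a Rankin--Selberg motive: the $L$-function has a simple zero, a certain cycle is non-zero, and the Chow group has rank one. Among the known results, Liu--Tian--Xiao--Zhang--Zhu \cite{LTXZZ} pass from a non-zero cycle class to the Selmer group, and Disegni--Zhang \cite{DZ} pass from a simple zero of a $p$-adic $L$-function to the cycle. Li--Liu \cite{LL} pass from a simple zero of a standard $L$-function to the Chow group. Each of these starts from a non-vanishing hypothesis which, in large rank, is not known for any twist of a given motive. On the other hand, Skinner--Urban \cite{SU} and Bella\"iche--Chenevier \cite{BC} obtain Selmer classes from the root number alone, but their classes are not known to come from cycles.

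The aim of this paper is to prove versions of the two complements above for Rankin--Selberg motives of unbounded rank, one of whose factors has rank two. Let us state the results.

Fix an odd prime $p$. Let $f$ be a newform without complex multiplication, of trivial character and weight $2w\geq4$. Let $\tau$ be its unitary automorphic representation. Let $A$ be its $p$-adic Galois representation, normalized by $\det A=\BQ_p(1)$, and put $B:=A(-1)=A^\vee$. Let $k\geq2$, and let $\Sigma$ be a self-dual cuspidal automorphic representation of $\GL_{2k}(\BA)$ with archimedean parameter
\[
 \bigoplus_{i=1}^k\Ind_{\BC^\times}^{W_\BR}(z/\ov z)^{a_i},\qquad a_1>\dots>a_k>0,\quad a_i\in\BZ .
\]
Let $\eta$ be its central character and $M$ its Galois representation, which has weight $0$. We study
\[
 V:=A\otimes M=\Hom(B,M)
\]
under the following hypotheses.
\begin{enumerate}
\item[(H1)] $a_1>w$, and neither $w$ nor $w-1$ is one of the $a_i$.
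\item[(H2)] $\eta\neq1$ or $4\mid k$.
\item[(H3)] $f$ and $\Sigma$ are unramified at $p$, the character $\eta_p$ is trivial, and $M$ is irreducible.
\item[(H4)] $\epsilon(1/2,\tau\times\Sigma)=-1$.
\end{enumerate}
The ramification away from $p$ is arbitrary.

Write $D$ for $D_{\rm crys}$ at $p$. Fix an eigenvalue $\beta$ of $\varphi$ on $D(B)$, and an eigenvector $e_\beta$; it is unique up to a scalar, by weak admissibility. A class in $H^1_f(\BQ_p,V)$ is a crystalline extension $0\to M\to E\to B\to0$. Since $M$ and $B$ have different weights, $e_\beta$ lifts uniquely to an eigenvector in $D(E)$. Its image in $D(E)/\Fil^{1-a_1}=D(M)/\Fil^{1-a_1}$, which is a line, defines a surjective linear form
\[
 \log_\beta\colon H^1_f(\BQ_p,V)\longrightarrow D(M)/\Fil^{1-a_1}.
\]
Up to sign, this is a component of the Bloch--Kato logarithm.

We call a class in $H^1(\BQ,V)$ \emph{algebraic} if it is the image of the Abel--Jacobi class of a homologically trivial cycle of codimension $r$ on a smooth projective variety $Z/\BQ$, under a Galois-equivariant map $H^{2r-1}(Z_{\ov\BQ})(r)\to V$. We use the same term over other number fields. The conjectures of Bloch and Kato predict that every class in $H^1_f(\BQ,V)$ is algebraic.

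\begin{theorem}\label{thm:A}
Assume {\rm(H1)--(H4)}. If $\log_\beta$ is injective on $H^1_f(\BQ,V)$, then $H^1_f(\BQ,V)$ has dimension one and is spanned by an algebraic class.
\end{theorem}

The hypothesis on $\log_\beta$ is analogous to the hypothesis on localization at $p$ in Skinner's converse theorem \cite{Sk}. Unlike the non-vanishing of a derivative, it can be arranged by twisting.

Let $F$ be an imaginary quadratic field. Let $n\geq3$ with $n\not\equiv2\bmod4$, and let $\Pi$ be a conjugate self-dual cuspidal representation of $\GL_n(\BA_F)$ with archimedean parameter $\bigoplus_i(z/\ov z)^{c_i}$, $c_i\in\BZ$. We assume that the $|c_i|$ are distinct, that none of them is $0$, $w-1$ or $w$, and that the largest exceeds $w$. Let $\rho_\Pi$ be the Galois representation of weight $0$ attached to $\Pi$, and put $N:=A|_{G_F}\otimes\rho_\Pi$. Consider the following large image condition.
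\begin{enumerate}
\item[(LI)] $N$ has a stable lattice $T$ over the Witt vectors of a finite field $\BF$. The image of $G_F$ in $\GL(T/pT)$ contains a perfect subgroup $\Gamma$ which acts absolutely irreducibly. Some $\gamma\in\Gamma$ has an eigenvalue $\zeta\in\BF^\times$ with one-dimensional eigenspace.
\end{enumerate}

\begin{theorem}\label{thm:B}
Assume that $\epsilon(1/2,\tau_F\times\Pi)=-1$. Let $p\geq5$ be a prime which splits in $F$, at which $f$ and $\Pi$ are unramified, and for which {\rm(LI)} holds. Then there are infinitely many ring class characters $\chi$ of $F$ such that $H^1_f(F,N\otimes\chi)$ has dimension one and is spanned by an algebraic class.
\end{theorem}

Here is an explicit series of examples. Let $\Delta$ and $g$ be the newforms of level one and weights $12$ and $16$, with Galois representations $A_\Delta$ and $A_g$. Let $F\neq\BQ(\sqrt{-3})$, and let $\psi_0$ be an unramified Hecke character of $F$, trivial on $\BA^\times$, with infinity type $(z/\ov z)^2$.

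\begin{corollary}\label{cor}
Let $j\geq1$. For all but finitely many primes $p$ split in $F$, the conclusion of Theorem \ref{thm:B} holds for $N=A_\Delta\otimes(\mathrm{Sym}^{2j}A_g)(-j)\otimes\psi_0$.
\end{corollary}

We now describe the proof of Theorem \ref{thm:A}. Because the root number is $-1$, there is a holomorphic cusp form $h$ on $\SO(2k+2,2)$ whose Hecke eigenvalues are those of $A\oplus M\oplus B$. The corresponding part of the compactly supported cohomology of the Shimura variety is an extension of copies of $M$ by copies of $A$. Its class is algebraic: it comes from the graph of the inclusion of the boundary. Extensions of this kind were introduced by Harder \cite{Ha}, cf.\ also \cite{BaC}, and the difficulty is to show that they do not split.

Suppose that the extension splits. Then a certain $p$-stabilization of $h$ is exact on the ordinary locus. Its primitive is an overconvergent eigenform in which two of the weights have changed places, as for Coleman's companion forms \cite{Co}. We deform this primitive and apply the method of Ribet \cite{Ri2}, Skinner--Urban and Bella\"iche--Chenevier, with Kisin's interpolation of crystalline periods \cite{Ki}. This gives a non-zero Selmer class, and the exchange of weights forces it into the kernel of $\log_\beta$. The new point is this link between the geometric extension and the deformation. Theorem \ref{thm:B} then follows by lowering Selmer ranks in the manner of Mazur--Rubin \cite{MR}.

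Let us also say what is not proved. We do not prove the Arithmetic Gan--Gross--Prasad conjecture, and we obtain no information on $L'(1/2)$ or on heights. Our cycles are graphs of inclusions of divisors, as in \cite{RSZ}, but they are different cycles, and the variety carrying them depends on $\chi$. Hypothesis (H1) excludes the Hodge weights $0$ and $-1$ for $V$, and with them the trivial coefficient system considered in \cite{RSZ}. Hypothesis (H2) makes our group quasi-split at all finite places. Like \cite[\S6.2]{RSZ}, we rely on the endoscopic classification, here in the form \cite{Ar,Ta}.

The paper is organized as follows. In Section \ref{s:group} we introduce the group and the form $h$. In Section \ref{s:coh} we determine the relevant part of the cohomology, and in Section \ref{s:cycles} we construct the cycles. Section \ref{s:ord} produces the overconvergent primitive. In Section \ref{s:def} we deform it and prove Theorem \ref{thm:A}. Section \ref{s:twist} contains the proofs of Theorem \ref{thm:B} and Corollary \ref{cor}.

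\subsection*{Notation}
We fix an isomorphism $\BC\simeq\ov\BQ_p$. Cohomology groups, cycles and Galois representations have coefficients in $\ov\BQ_p$, or in a sufficiently large finite extension of $\BQ_p$. Frobenius elements are geometric and correspond to uniformizers, so that $|\cdot|$ corresponds to $\BQ_p(1)$. The \emph{Hodge weights} of a de Rham representation are the jumps of its Hodge filtration. Thus $A$ corresponds to $\tau|\det|^{1/2}$; it has weight $-1$ and Hodge weights $-w,w-1$. The representation $B$ has weight $1$, so $|\beta|=p^{1/2}$. The Hodge weights of $M$ are the $\pm a_i$.

We use the following theorem freely \cite{CH,Ca}. A (conjugate) self-dual cuspidal representation of a general linear group over $\BQ$ or $F$, with regular integral infinitesimal character, is everywhere tempered. It has a semisimple de Rham Galois representation of weight $0$, with the expected Hodge weights, which is compatible with the local Langlands correspondence at every finite place, including those above $p$. The same holds for $f$, with the normalization above. Consequently, in a tensor product of such representations of total weight $j$, the Frobenius eigenvalues on the invariants of an open subgroup of inertia at $\ell\neq p$ have weight $\leq j$. By local duality and the Euler characteristic formula,
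\begin{equation}\label{eq:loc}
 H^1(\BQ_\ell,V)=0\qquad(\ell\neq p).
\end{equation}

\section{Group-theoretic setup}\label{s:group}

Until the end of Section \ref{s:def} we assume (H1)--(H4). Put $m:=k+2$ and $d:=2m-2$. Let $b=(b_1,\dots,b_m)$ be the integers $a_1,\dots,a_k,w,w-1$ in decreasing order. They are distinct and positive, and $b_1=a_1$.

\subsection{The group}
There is a positive definite quadratic space $W_0/\BQ$ of dimension $2k$ and discriminant character $\eta$ such that $\SO(W_0)$ is quasi-split at every prime. Indeed, if $\eta=1$, take a sum of copies of $E_8\otimes\BQ$. Otherwise note that $\eta_\infty(-1)=(-1)^k$, and adjust the product of the Hasse invariants at a prime $\ell$ with $\eta_\ell\neq1$, where both local spaces have quasi-split groups. Let $W$ be the sum of $W_0$ and two hyperbolic planes, and put $G:=\SO(W)$. It has signature $(d,2)$ and is split at $p$. Let $Q$ be a parabolic subgroup with Levi factor $\GL_2\times\SO(W_0)$.

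Let $\vartheta$ be the automorphism of $G$ given by a rational reflection of $W_0$. We choose it, together with a lattice in $W$ adapted to the decomposition, so that the lattice is stable under the reflection and self-dual at $p$. Let $S\not\ni p$ be a finite set of primes, containing $2$, outside which the lattice is self-dual and $f$ and $\Sigma$ are unramified. We use the level $K=\prod K_\ell$, where $K_\ell$ is the stabilizer of the lattice for $\ell\notin S$, and a deep principal congruence subgroup for $\ell\in S$. Thus $K$ is neat, and $K_\ell$ has an Iwahori factorization with respect to $Q$ for $\ell\in S$. Let $\wt\CH$ be the tensor product of the $\vartheta$-invariants in the local Hecke algebras of level $K$.

For $\ell\notin S\cup\{p\}$, let $P_\ell$ be the Hecke polynomial, that is, the characteristic polynomial of the Satake parameter in $\mathrm O_{2m}$. Let $\BT^0\subset\wt\CH$ be generated by the coefficients of the $P_\ell$. Let $x$ be the character of $\BT^0$ which sends $P_\ell$ to the characteristic polynomial of Frobenius on
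\[
 \rho_x:=A\oplus M\oplus B .
\]
A subscript $x$ on a Hecke module denotes the generalized eigenspace.

Let $X/\BQ$ be the Shimura variety of $G$ of level $K$; it has dimension $d$. Let $\CV$ be the local system of weight $0$ attached to the algebraic representation whose dual has infinitesimal character $b$.

\subsection{The Arthur packet}

\begin{proposition}\label{p:arthur}
\begin{enumerate}
\item[(i)] There is a cuspidal representation $\pi$ of $G(\BA)$, spherical outside $S$, such that $\pi_\infty$ is the holomorphic discrete series of infinitesimal character $b$, and such that for every prime $\ell$
\begin{equation}\label{eq:emb}
 \pi_\ell\hookrightarrow\Ind_Q^G\bigl(\tau_\ell|\det|^{-1/2}\otimes\sigma_\ell\bigr).
\end{equation}
Here the induction is normalized, and $\sigma_\ell$ is tempered with the parameter of $\Sigma_\ell$.
\item[(ii)] The $L^2$-cohomology $H^d_{(2)}(X,\CV)_x$ is cuspidal. The multiplicity space of each simple $\wt\CH$-module in it has dimension $2k$, with Hodge types $(d/2\pm a_i,\,d/2\mp a_i)$, $1\le i\le k$.
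\end{enumerate}
\end{proposition}

\begin{proof}
Since $G$ is quasi-split at all primes and $b$ is regular and algebraic, Arthur's multiplicity formula holds \cite[Th.\ 4.0.1]{Ta}. The only parameter with Hecke character $x$ is $\psi=\Sigma[1]\boxplus\tau[2]$. Its component group modulo the center has order two and is generated by $s_\psi$. We have $m_\psi=2$ and $\epsilon_\psi(s_\psi)=\epsilon(1/2,\tau\times\Sigma)=-1$. The packets at the finite places are multiplicity free \cite{Moe}. Hence a member of the global packet, taken up to $\vartheta$ at each place, occurs twice if the product of its local signs $\langle s_\psi,\cdot\rangle$ is $-1$, and otherwise does not occur. As $b_m\neq0$, the automorphism $\vartheta$ moves the infinitesimal character $b$. It preserves the discrete spectrum, so exactly one of the two copies has infinitesimal character $b$.

The archimedean packet is the Adams--Johnson packet, cf.\ \cite[\S3]{Ta}. One member is attached to the Levi subgroup $\U(1,1)\times\U(1)^k$; it has sign $+1$, and cohomology only in degrees $d\pm1$. The others are $k$ discrete series, attached to compact Levi subgroups $\U(2)\times\U(1)^k$, and they have sign $-1$. The $i$th has non-compact entry $\pm a_i$ in its Harish-Chandra parameter, and contributes two lines, of types $(d/2\pm a_i,d/2\mp a_i)$. Discrete automorphic representations with tempered archimedean component are cuspidal, by a theorem of Wallach. This proves (ii).

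The first of these discrete series is holomorphic because $a_1=b_1$. At a prime $\ell$, the packet contains the Langlands quotient of $\Ind_Q^G(\tau_\ell|\det|^{1/2}\otimes\sigma_\ell)$, with sign $+1$, for each $\sigma_\ell$ with the parameter of $\Sigma_\ell$ \cite[Prop.\ 7.4.1]{Ar}. This quotient and its $\vartheta$-conjugate admit embeddings of the form \eqref{eq:emb}. We choose the spherical one for $\ell\notin S$, and obtain (i).
\end{proof}

\subsection{Hecke operators at $p$ and at $S$}
Suppose that a compact open subgroup $K'$ has an Iwahori factorization with respect to a parabolic subgroup with modulus character $\delta$, and that $t$ is a positive central element of the Levi factor. Under the projection to the normalized Jacquet module, the operator $\delta^{1/2}(t)[K'tK']$ becomes the action of $t$. For strictly positive $t$, this projection identifies the part of the $K'$-invariants on which the operator is invertible with the corresponding invariants of the Jacquet module \cite[\S4]{Cas}.

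For $\ell\in S$, let $u_\ell$ be this operator for $Q$, $K_\ell$ and the scalar $\ell\in\GL_2(\BQ_\ell)$. At $p$, choose a Borel subgroup contained in $Q$, with Iwahori subgroup $I\subset K_p$. Let $u_t$ be this operator for $I$, where $t$ runs through the values at $p$ of the dominant cocharacters. We write $u_1$ and $u_2$ for the operators attached to $t=(p,1,\dots,1)$ and $t=(p,p,1,\dots,1)$. Let $\BT$ be the commutative algebra generated by $\BT^0$, the $u_\ell$ and the $u_t$.

The representation $\tau_p$ is an irreducible unramified principal series. So \eqref{eq:emb} embeds $\pi_p$ into the principal series of an unramified character $\xi=(\xi_1,\dots,\xi_m)$ with $\xi_1(p)=\beta$ and $\xi_1\xi_2(p)=p$. We extend $x$ to $\BT$ by $x(u_\ell)=\ell$ and $x(u_t)=\xi(t)$. In particular,
\begin{equation}\label{eq:x}
 x(u_1)=\beta,\qquad x(u_2)=p .
\end{equation}

\begin{lemma}\label{l:h}
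If the $K_\ell$, $\ell\in S$, are small enough, there is a holomorphic form $h\in\pi^K$ whose component in the generalized $x$-eigenspace of $\BT$ on $\pi^{K^pI}$ is non-zero.
\end{lemma}

\begin{proof}
For $\ell\in S$, the Jacquet module of $\pi_\ell$ has the quotient $\tau_\ell|\det|^{-1/2}\otimes\sigma_\ell$, on which the scalar $\ell$ acts by $\ell$. At $p$, evaluation at $1$ in the principal series is a linear form on which $u_t$ acts by $\xi(t)$, and it does not vanish on the spherical vector.
\end{proof}

We fix such $K$ and $h$. The next lemma will control ramification in families.

\begin{lemma}\label{l:jac}
Let $\pi'$ be an irreducible tempered representation of $G(\BQ_\ell)$, and let $\phi$ be its parameter, viewed as a $2m$-dimensional Weil--Deligne representation. Let $j\in\{1,2\}$. Suppose that the center of $\GL_j$ acts by $\omega$ on an irreducible subquotient of the normalized Jacquet module of $\pi'$ for $\GL_j\times\SO_{2m-2j}$. Then $\omega$ is a subrepresentation of $\bigwedge^j\phi$.
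\end{lemma}

\begin{proof}
Let $\Pi_\phi$ be the tempered representation of $\GL_{2m}(\BQ_\ell)$ with parameter $\phi$. Its twisted character is the transfer of the sum of the characters in the packet of $\phi$ \cite[Th.\ 2.2.1]{Ar}. Transfer commutes with Jacquet functors \cite[\S6 and App.\ C]{Xu}. There is no cancellation in the sum over the packet. Hence $\omega$ is the central character of the first factor in a constituent of the Jacquet module of $\Pi_\phi$ for $\GL_j\times\GL_{2m-2j}\times\GL_j$. By the geometric lemma and Zelevinsky's formula for discrete series, the cuspidal support of this factor is a union of upper ends of the segments of $\Pi_\phi$. These define a $j$-dimensional subrepresentation of $\phi$ with determinant $\omega$.
\end{proof}

\section{The cohomology of the Shimura variety}\label{s:coh}

We first give a way to recognize a Galois representation from a congruence relation; comp.\ \cite{Ne}.

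\begin{lemma}\label{l:rec}
Let $R_0$ be an irreducible de Rham representation of $G_\BQ$ with distinct Hodge weights. Let $R$ be a semisimple de Rham representation such that, for all $g\in G_\BQ$, every eigenvalue of $g$ on $R$ is an eigenvalue of $g$ on $R_0$. Assume either that $R_0=A$, or that $R$ and $R_0$ have the same Hodge weights with multiplicities. Then $R$ is a sum of copies of $R_0$.
\end{lemma}

\begin{proof}
Let $\mathbf G$ be the Zariski closure of the image of $G_\BQ$ on $R_0\oplus R$. It is reductive, and the condition on eigenvalues holds for all its elements. Choose a maximal torus $\mathbf T$ and a Borel subgroup containing it. Every weight of $\mathbf T$ on $R$ is a weight on $R_0$. The Hodge--Tate cocharacter is conjugate into $\mathbf T$, so the weights of $R_0$ have multiplicity one and are separated by it. It follows that all weights of $R_0$ have the same multiplicity $e$ in $R$. In the second case this is clear, with $e=1$. In the first case the Weyl group exchanges the two weights, since $f$ has no complex multiplication.

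By Clifford theory, $R_0=\Ind_{\mathbf G'}^{\mathbf G}R'$ with $R'$ irreducible on $\mathbf G^\circ$, and $R=\Ind_{\mathbf G'}^{\mathbf G}(R'\otimes\Xi)$ for an $e$-dimensional representation $\Xi$ of the finite group $\mathbf G'/\mathbf G^\circ$. Represent an element of this group by some $g$ normalizing the Borel pair. Then $g$ fixes the highest weight $\mu$ of $R'$. Choose an inner product on $X^*(\mathbf T)_\BQ$ invariant under the normalizer of $\mathbf T$ in $\mathbf G$. A positive multiple of $\mu$ defines a cocharacter $\mu^*$ commuting with $g$. All weights $\mu'$ of $R_0$ have length at most that of $\mu$, so $\langle\mu',\mu^*\rangle<\langle\mu,\mu^*\rangle$ for $\mu'\neq\mu$.

The eigenvalues of $g\mu^*(s)$ on $R_0$ and on $R$ are monomials in $s$, and those of highest degree come from the $\mu$-weight spaces. Comparing them for generic $s$ shows that all eigenvalues of $\Xi(g)$ are $1$. Hence $\Xi$ is trivial.
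\end{proof}

Put $H:=H^d_c(X_{\ov\BQ},\CV)(d/2)$, and let $H_x$ be the generalized eigenspace of $\BT^0$.

\begin{proposition}\label{p:coh}
The weight filtration gives an exact sequence of Galois representations
\begin{equation}\label{eq:ext}
 0\longrightarrow H^-\longrightarrow H_x\longrightarrow H^0\longrightarrow0,
\end{equation}
where $H^0$ is a direct sum of copies of $M$, and all irreducible constituents of $H^-$ are isomorphic to $A$.
\end{proposition}

\begin{proof}
The weights of $H$ are $\leq0$. Let $H^-\subset H_x$ be the part of negative weight. For almost all $\ell$, the congruence relation says that $P_\ell(\mathrm{Frob}_\ell)$ kills $H$; see \cite[\S5]{DHKZ} together with Poincar\'e duality, and comp.\ \cite{Li}. So the Frobenius eigenvalues on $H_x$ are among those on $\rho_x$. By weights, those on $H^-$ are eigenvalues on $A$, and those on $H^0$ are eigenvalues on $M$. The same then holds for all elements of $G_\BQ$, by Chebotarev's theorem. Lemma \ref{l:rec} gives the claim on $H^-$.

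The top graded piece $H^0$ surjects onto the $x$-part of the interior cohomology, which contains that of the cuspidal cohomology. It also injects into the intersection cohomology of the minimal compactification, which is the $L^2$-cohomology \cite{Lo}. By Proposition \ref{p:arthur}(ii), the $x$-parts of all these spaces coincide. The Hodge filtration on cuspidal classes is the one given by the types of harmonic forms, cf.\ \cite{Hs,LLZ}. Thus $H^0$ is a direct sum of multiplicity spaces, each a Galois representation of dimension $2k$ with Hodge weights $\pm a_i$. By Lemma \ref{l:rec} the semisimplification of each is $M$. Since $M$ is irreducible, each is isomorphic to $M$.
\end{proof}

\section{The boundary cycles}\label{s:cycles}

A Shimura variety for $\mathrm{GSpin}(W)$ is a finite \'etale cover of $X$, and it carries the Kuga--Satake abelian scheme. For a suitable fiber power $U$ of this abelian scheme and a suitable even integer $i$, the representation $H$ is a direct summand of $H^i_c(U_{\ov\BQ})(i/2)$. The variety $U$ is a mixed Shimura variety. Let $Z/\BQ$ be a smooth projective toroidal compactification of $U$ whose boundary has simple normal crossings \cite{Pi}. Let $\partial Z$ be the disjoint union of the components of the boundary.

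For $\kappa\geq2$ and a level $L\geq3$, let $\CW_{\kappa,L}$ be Scholl's Chow motive \cite{Sc}. It is a summand of the motive of a Kuga--Sato variety, and its realization is the parabolic cohomology of weight $\kappa$ and level $L$, placed in degree $\kappa-1$. For $\kappa=2$ it is $h^1$ of the modular curve.

\begin{lemma}\label{l:motive}
The Galois representation $H^{i-1}(\partial Z_{\ov\BQ})(i/2)$ is semisimple. Every equivariant map from it to $A$ is induced by a correspondence from $\partial Z$ to some $\CW_{2w,L}$, with $A$ viewed as a direct summand of the realization of $\CW_{2w,L}(w)$.
\end{lemma}

\begin{proof}
Let $\CC$ be the category of summands of finite sums of Tate twists of Artin motives and of the $\CW_{\kappa,L}$. Let $\langle\CC\rangle$ be the thick subcategory it generates in Voevodsky's category of motives.

The relative motive of a power of the universal elliptic curve is a sum of Tate twists of symmetric powers of its $h^1$. The motive of the open modular curve with coefficients in such a symmetric power differs from Scholl's motive by Artin--Tate motives coming from the cusps. So $\langle\CC\rangle$ contains the motives, with or without compact support, of the powers of the universal elliptic curve. It also contains those of torus torsors over them, by the localization triangle for the zero section of a line bundle.

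The rational boundary components for $\mathrm{GSpin}(W)$ are modular curves and points. By \cite[Ch.\ 7, 12]{Pi}, each stratum of $\partial Z$ is therefore a finite quotient of a torus torsor. The base of the torsor is either zero-dimensional, or an abelian scheme over a modular curve which is isogenous to a power of the universal elliptic curve. By localization, the motive of $\partial Z$ lies in $\langle\CC\rangle$. Since it is a Chow motive, it lies in $\CC$, which is the heart of the weight structure on $\langle\CC\rangle$ \cite[\S\S4.3, 5.2]{Bo}.

The realizations of objects of $\CC$ are semisimple. Among the generators, $A$ occurs only in the $\CW_{2w,L}(w)$. There its multiplicity space is the space of vectors of level $L$ in the irreducible representation of $\GL_2(\BA_f)$ attached to $f$. All linear maps between these spaces, extended by zero on the other newforms, are induced by Hecke correspondences. The lemma follows.
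\end{proof}

\begin{proposition}\label{p:cycle}
If \eqref{eq:ext} does not split, then $H^1_f(\BQ,V)$ contains a non-zero algebraic class.
\end{proposition}

\begin{proof}
We omit the base change to $\ov\BQ$ and the twist by $i/2$. The relative cohomology of $\partial Z\to Z$ sits in an exact sequence
\begin{equation}\label{eq:rel}
 0\to\coker\bigl(H^{i-1}(Z)\to H^{i-1}(\partial Z)\bigr)\to H^i(Z,\partial Z)\to\ker\bigl(H^i(Z)\to H^i(\partial Z)\bigr)\to0 .
\end{equation}
By the weight spectral sequence, the kernel of $H^i_c(U)\to H^i(Z,\partial Z)$ is the part of weight $\leq-2$. So \eqref{eq:ext} embeds into \eqref{eq:rel}. In particular $H^-$ is a direct sum of copies of $A$, by Lemma \ref{l:motive}.

Since \eqref{eq:ext} does not split, there are an embedding $M\to H^0$ and a projection $q\colon H^-\to A$ such that the induced extension has a non-zero class
\[
 c\in H^1\bigl(\BQ,\Hom(M,A)\bigr)=H^1(\BQ,V).
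\]
Here we use that $M$ is self-dual. The representation $H$ is crystalline at $p$, see (a) in Section \ref{s:ord}. Together with \eqref{eq:loc}, this gives $c\in H^1_f(\BQ,V)$.

By semisimplicity, $q$ extends to the cokernel in \eqref{eq:rel}. By Lemma \ref{l:motive}, the resulting map $H^{i-1}(\partial Z)\to A$ is induced by a correspondence to some $\CW_{2w,L}$. Compose it with the graph of $\partial Z\to Z$. We obtain a cycle $z$ on $Z\times Z'$, where $Z'$ is a Kuga--Sato variety. It induces zero on cohomology, because $\CW_{2w,L}$ has cohomology in one degree only and the image of $H^{i-1}(Z)$ is killed. So $z$ is homologically trivial.

The cycle $z$ induces the composite $R\Gamma(Z)\to R\Gamma(\partial Z)\to A[1-i]$ in the derived category of Galois modules. The class of this composite in $\mathrm{Ext}^1(H^i(Z),A)$ is the image of the Abel--Jacobi class of $z$ under the K\"unneth projection to $\Hom(H^i(Z),A)$, cf.\ \cite[\S9]{Ja}. Comparing cones shows that its restriction to the right-hand term of \eqref{eq:rel} is, up to sign, the push-out of \eqref{eq:rel} along $q$. Its restriction to $M$ is therefore $\pm c$.
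\end{proof}

\section{Frobenius on the ordinary locus}\label{s:ord}

The variety $X$ has a smooth model over $\BZ_{(p)}$, with a smooth projective toroidal compactification $\ov X$ whose boundary has relative normal crossings \cite{MP}. Here and below, constructions involving the Kuga--Satake scheme are made for $\mathrm{GSpin}(W)$ and descend to $X$.

For $\nu\in\BZ^m$ with $\nu_2>\dots>\nu_{m-1}>|\nu_m|$, let $\omega_\nu$ be the subcanonical extension of the automorphic vector bundle with parameter $\nu$. The labeling is by infinitesimal character: if also $\nu_1>\nu_2$, the sections of $\omega_\nu$ are the cusp forms in the holomorphic discrete series with Harish-Chandra parameter $\nu$. Put
\[
 b':=(b_2,b_1,b_3,\dots,b_m).
\]
Let $S^\dagger_\nu$ be the space of sections of $\omega_\nu$ which overconverge on the ordinary locus of $\ov X$. We recall three standard facts.

\begin{enumerate}
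\item[(a)] The canonical extension of the de Rham realization of $\CV$ is a filtered log $F$-isocrystal, obtained from that of the Kuga--Satake scheme. The representation $H$ is crystalline. Up to the twist by $d/2$, the filtered $\varphi$-module $D(H)$ is the $d$th hypercohomology of the subcanonical log de Rham complex, compatibly with Hecke operators \cite{Fa,MP}; comp.\ \cite[\S7]{In}.
\item[(b)] The subcanonical dual BGG complex is a filtered quasi-isomorphic direct summand of this de Rham complex. Its terms in degrees $d-1$ and $d$ form a Hecke-equivariant differential operator
\[
 \Theta\colon\omega_{b'}\longrightarrow\omega_b ,
\]
and $H^0(\ov X,\omega_b)$ maps to $\Fil^{b_1}D(H)$ \cite[Ch.\ VI]{FC}, \cite{LLZ}. Note that $b'$ is the reflection of $b$ in the non-compact simple root.
\item[(c)] The ordinary locus of the minimal compactification is affinoid, and the $\omega_\nu$ have no higher direct images on the minimal compactification \cite[\S4]{BP}. So the $\omega_\nu$ have no higher overconvergent cohomology on the ordinary locus.
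\end{enumerate}
By (b) and (c), restriction to the ordinary locus is a map
\[
 \res\colon D(H)\longrightarrow S^\dagger_b/\Theta S^\dagger_{b'},
\]
which sends the class of a cusp form to its restriction.

The canonical subgroup identifies a strict neighborhood of the ordinary locus with an open subset of the Shimura variety whose level at $p$ is the parahoric fixing an isotropic line modulo $p$. In this way $u_1$ acts on $S^\dagger_\nu$. Pulling back to Iwahori level gives a $u_1$-equivariant injection of $S^\dagger_\nu$ into the usual space $S^\dagger_\nu(I)$ of overconvergent cusp forms, on which $\BT$ acts. We normalize the action at $p$ to agree with the action on classical forms, so that $\Theta$ commutes with $\BT$.

\begin{lemma}\label{l:frob}
We have $u_1\circ\res=\res\circ\,\varphi^{-1}$.
\end{lemma}

\begin{proof}
The argument is the same as for modular curves \cite{Co}. Division by the canonical subgroup defines an overconvergent lift $\Phi$ of Frobenius, finite flat of degree $p^d$. The quotient isogeny lifts the Frobenius isogeny. Hence the isomorphism $\Phi^*\CV_{\rm dR}\simeq\CV_{\rm dR}$ which it induces is the Frobenius structure in (a). No scalar intervenes, because the center of $\mathrm{GSpin}(W)$ acts trivially on $\CV$. So Frobenius acts on the cohomology of the ordinary locus by $\Phi^*$ followed by this isomorphism, compatibly with restriction.

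On this locus the Hecke correspondence of $(p,1,\dots,1)$ is the transpose of the graph of $\Phi$. Its operator $p^{d/2}u_1$ is the inverse of the same isomorphism, followed by the trace along $\Phi$. The composite of the two operators is therefore $p^d$. After the twist by $d/2$ this reads $u_1\varphi=1$.
\end{proof}

\begin{proposition}\label{p:comp}
If \eqref{eq:ext} splits, then the character $x$ of $\BT$ occurs in $S^\dagger_{b'}(I)$.
\end{proposition}

\begin{proof}
A splitting gives $D(H_x)=D(H^-)\oplus D(H^0)$ as filtered $\varphi$-modules. The class of $h$ lies in $\Fil^{a_1}D(H_x)$. The Hodge weights of $A$ are smaller than $a_1$, so this class lies in $D(H^0)$. Let $P$ be the characteristic polynomial of $\varphi^{-1}$ on $D(H^0)$. Its roots have absolute value $1$, hence $P(\beta)\neq0$. By Lemma \ref{l:frob},
\[
 P(u_1)h=\Theta h'\quad\text{for some }h'\in S^\dagger_{b'} .
\]
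Pull this identity back to Iwahori level. For strictly dominant $t$, the operator $u_t$ is compact and $x(u_t)\neq0$. So there are projectors $e_x$ onto the finite-dimensional generalized $x$-eigenspaces, and they commute with $\Theta$. We have $e_xh\neq0$ by Lemma \ref{l:h}, and $P(u_1)$ is invertible on the $x$-eigenspace by \eqref{eq:x}. Hence $\Theta e_xh'\neq0$, and so $e_xh'\neq0$.
\end{proof}

\section{Deformation and the converse theorem}\label{s:def}

We use the following result from \cite[\S6]{BP}. It is the case of their theory attached to the identity of the Weyl group, where the cuspidal cohomology is concentrated in degree zero.

\begin{theorem}[Boxer--Pilloni]\label{t:BP}
Let $x$ be a character of $\BT$ of finite slope which occurs in $S^\dagger_{\nu^0}(I)$. There are an affinoid neighborhood $\Omega$ of $\nu^0$ in the $m$-dimensional weight space, and a finite projective $\CO(\Omega)$-module $\mathcal P$ with commuting actions of $\BT^0$, of the $u_\ell$, and of invertible operators $\wt u_t$, with the following properties. On the fiber $\mathcal P_\nu$ at an integral weight $\nu$, put $u_t:=\nu(t)^{-1}\wt u_t$. Then $x$ occurs in $\mathcal P_{\nu^0}$. If $\nu\in\Omega$ is integral, dominant and sufficiently far from the walls, every character of $\BT$ in $\mathcal P_\nu$ occurs in the classical cusp forms of weight $\nu$ and level $K^pI$.
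\end{theorem}

\begin{proposition}\label{p:selmer}
If $x$ occurs in $S^\dagger_{b'}(I)$, then there is a non-zero class $c\in H^1_f(\BQ,V)$ with $\log_\beta(c)=0$.
\end{proposition}

\begin{proof}
\emph{Step 1: a curve through $x$.} Apply Theorem \ref{t:BP} with $\nu^0=b'$. Restrict $\mathcal P$ to a small disc around $s=0$ in the line
\[
 \nu=b'+s\,(m,m-1,\dots,1).
\]
The algebra generated by the Hecke operators is finite and torsion-free over the disc. Let $Y$ be the normalization of an irreducible component through the point defined by $x$, and denote by $x$ also a point of $Y$ above it. Then $Y$ is a smooth affinoid curve, finite and surjective over the disc. Call $y\in Y$ \emph{classical} if it lies over a large positive integer $s$ divisible by $p-1$. These points are Zariski dense.

A classical point $y$ comes from a cuspidal representation $\pi_y$ with infinitesimal character $\nu=\nu(y)$. Any two of the numbers $\pm\nu_i$ differ by more than $1$, so the Arthur parameter of $\pi_y$ is generic. Therefore $\pi_y$ is tempered. It has a semisimple Galois representation $\rho_y$ of dimension $2m$ and weight $0$, with Hodge weights $\pm\nu_i$, which is compatible with the local parameters of $\pi_y$ at all primes.

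The traces of the $\rho_y$ interpolate to a continuous pseudocharacter $G_\BQ\to\CO(Y)$, unramified outside $S\cup\{p\}$ \cite[Prop.\ 7.1.1]{Ch}. At $x$ it is the trace of $\rho_x$. After replacing $Y$ by a finite normal cover, it is the trace of a sum $\rho=\rho_1\oplus\dots\oplus\rho_r$ of absolutely irreducible representations over the fraction field of $\CO(Y)$. These have stable $\CO(Y)$-lattices, on which the action is continuous, cf.\ \cite[Lem.\ 7.8.11]{BC}.

\smallskip
\emph{Step 2: a lattice.} Number the $\rho_i$ so that $B$ occurs in the reduction of $\rho_1$ at $x$. We claim that $\dim\rho_1>2$. At a classical point, $\det\rho_1$ is a de Rham character of $G_\BQ$ of weight $0$, hence of finite order. So the Sen weight of $\det\rho_1$ vanishes identically on $Y$. This excludes that its value at $x$ is $\det B=\BQ_p(-1)$, and proves the claim.

Let $\mathcal A$ be the image of $\widehat\CO_{Y,x}[G_\BQ]$ in the endomorphisms of the completion of $\rho_1$. It is finite over a complete discrete valuation ring. So there is an idempotent $e$ such that $\mathcal Ae$ is the projective cover of $B$. For a non-zero vector $v$ in the image of $e$, the module $\mathcal Av$ is a lattice, by irreducibility. It is a quotient of $\mathcal Ae$, so $B$ is its unique simple quotient. Choose a stable $\CO(Y)$-lattice in $\rho_1$ with this completion at $x$, and let $L$ be its direct sum with stable lattices in the other $\rho_i$.

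The fiber $L_x$ has constituents $A$, $M$ and $B$, each once. By the claim, it has a quotient which is a non-split extension
\begin{equation}\label{eq:E}
 0\longrightarrow C\longrightarrow E\longrightarrow B\longrightarrow0,\qquad C\in\{A,M\}.
\end{equation}
Each $\rho_i$ stays irreducible outside finitely many points. After discarding these, $L_y\simeq\rho_y$ for all classical $y$.

We shall use the following remark twice. An element of $\bigwedge^2E$ with non-zero image in $\bigwedge^2B$ defines by contraction a map $B^\vee\to E$ whose composite with $E\to B$ is an isomorphism. It therefore defines a splitting of \eqref{eq:E}.

\smallskip
\emph{Step 3: the primes $\ell\in S$.} Let $y$ be classical with $u_\ell(y)\neq0$; this excludes finitely many points. By Lemma \ref{l:jac}, the Weil--Deligne representation of $\bigwedge^2\rho_y$ contains a character $\omega$ with $\omega(\ell)=u_\ell(y)$. It is trivial on $1+\ell^a\BZ_\ell$, for an exponent $a$ depending only on $K_\ell$. Thus, over $\BQ_\ell(\mu_{\ell^a})$, the space $\bigwedge^2L_y$ has a non-zero vector fixed by inertia on which Frobenius acts by $u_\ell(y)$.

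This is a Zariski closed condition on $y$, so it holds at $x$. There the eigenvalue is $\ell$, which has weight $2$ and is the eigenvalue on $\bigwedge^2B$. The kernel of $\bigwedge^2L_x\to\bigwedge^2B$ has a filtration with graded pieces of weight $\leq1$, and so contains no such vector. By the remark, \eqref{eq:E} splits over $\BQ_\ell(\mu_{\ell^a})$, and hence over $\BQ_\ell$.

\smallskip
\emph{Step 4: the prime $p$.} For $j=1,2$, let $\delta_j\colon\BQ_p^\times\to\CO(Y)^\times$ be the character with $\delta_j(p)=\wt u_j$ which is given by $z^{\nu_1+\dots+\nu_j}$ on $\BZ_p^\times$. Consider a point $y$ of integral weight. Maps from the rank one $(\varphi,\Gamma)$-module of $\delta_{j,y}$ over the Robba ring to $D_{\rm rig}(\bigwedge^jL_y)$ are the same as elements of
\begin{equation}\label{eq:period}
 \Fil^{-(\nu_1+\dots+\nu_j)}\cap D\bigl(\textstyle\bigwedge^jL_y\bigr)^{\varphi=u_j(y)} .
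\end{equation}
If $y$ is classical, the filtration step is the whole space, and \eqref{eq:period} is non-zero by Lemma \ref{l:jac}. The cohomology of a family of $(\varphi,\Gamma)$-modules is a perfect complex compatible with base change \cite[Ths.\ 4.4.3, 4.4.5]{KPX}. So the dimension of $H^0$ of the fibers is upper semicontinuous, and \eqref{eq:period} is non-zero at $x$.

For $j=2$ we obtain a vector in $D(\bigwedge^2L_x)$ with eigenvalue $p$. As in Step 3, weights show that its image in $D(\bigwedge^2B)$ is non-zero. By the remark, \eqref{eq:E} splits equivariantly after tensoring with $B_{\rm crys}$. So $E$ is crystalline.

For $j=1$ we use that $\nu_1(x)=b_2$. We obtain a vector in $\Fil^{-b_2}D(L_x)$ with eigenvalue $\beta$. By weights, its image in $D(B)$ is non-zero. Since $b_2\leq a_1-1$, we conclude that
\begin{equation}\label{eq:fil}
 \text{the eigenvector in $D(E)$ which lifts $e_\beta$ lies in $\Fil^{1-a_1}D(E)$.}
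\end{equation}

\smallskip
\emph{Step 5: conclusion.} By Steps 3 and 4, the class $c$ of \eqref{eq:E} is a non-zero element of $H^1_f(\BQ,\Hom(B,C))$. Suppose that $C=A$. Then $\Hom(B,C)=\BQ_p(1)\oplus(\ad^0A)(1)$. The group $H^1_f(\BQ,\BQ_p(1))=\BZ^\times\otimes\BQ_p$ is zero. We have $H^1_f(\BQ,\ad^0A)=0$ by Newton--Thorne \cite[Th.\ B]{NT}, since $f$ has no complex multiplication. Both $D(\ad^0A)/\Fil^0$ and $H^0(\BR,\ad^0A)$ are lines, so Poitou--Tate duality gives $H^1_f(\BQ,(\ad^0A)(1))=0$. This is a contradiction.

Hence $C=M$ and $c\in H^1_f(\BQ,V)$. Finally, \eqref{eq:fil} says that $\log_\beta(c)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Since $\log_\beta$ is injective, $\dim H^1_f(\BQ,V)\leq1$. For the same reason, Propositions \ref{p:comp} and \ref{p:selmer} show that \eqref{eq:ext} does not split. Now apply Proposition \ref{p:cycle}.
\end{proof}

\section{Ring class twists}\label{s:twist}

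We take up the notation and hypotheses of Theorem \ref{thm:B}. A superscript $c$ denotes conjugation in $F/\BQ$. Call a character $\chi$ \emph{admissible} if $\chi=\mu/\mu^c$, where $\mu$ is a Hecke character of $F$ of finite order, ramified only at split primes not above $p$. Such a $\chi$ is a ring class character, and $\chi_v=1$ at every non-split place $v$.

\begin{lemma}\label{l:AI}
For admissible $\chi$, the automorphic induction $\Sigma$ of $\Pi\otimes\chi$ satisfies {\rm(H1)--(H4)}, with $k=n$.
\end{lemma}

\begin{proof}
The sets $\{c_i\}$ and $\{-c_i\}$ are disjoint. Hence $\Sigma$ is cuspidal, and $M=\Ind_F^\BQ(\rho_\Pi\otimes\chi)$ is irreducible, since $\rho_\Pi$ is irreducible by (LI). The representation $\Sigma$ is self-dual, and its $a_i$ are the $|c_i|$. The central character of $\Pi\otimes\chi$ is trivial on norms from $F$ and on $\BR^\times$, hence on $\BA^\times$. So $\eta=\eta_{F/\BQ}^n$. This gives (H1)--(H3).

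The root number in (H4) equals $\epsilon(1/2,\tau_F\times(\Pi\otimes\chi))$. Compute it with an additive character trivial on $\BA$. The factors at non-split places do not depend on $\chi$. A pair of split places contributes the value at $-1$ of the determinant of a $2n$-dimensional parameter, which is unchanged by twisting. This gives (H4).
\end{proof}

By Shapiro's lemma, $H^1_f(\BQ,V)=H^1_f(F,N\otimes\chi)$, and algebraic classes go to algebraic classes. The form $\log_\beta$ factors through one of the two places above $p$. By Theorem \ref{thm:A}, it remains to find infinitely many admissible $\chi$ for which $\log_\beta$ is injective on $H^1_f(F,N\otimes\chi)$.

\subsection{A preliminary twist}
Choose a split prime $\fkq_0\nmid p$ at which $N$ is unramified, with norm congruent to $1$ modulo $|\BF^\times|\cdot|O_F^\times|$. There is a character $\mu$ of order prime to $p$, ramified only at $\fkq_0$, whose reduction maps the inertia group onto $\BF^\times$. We replace $\Pi$ and $T$ by their twists by $\mu/\mu^c$, enlarging $\BF$ as needed. The residual image still contains $\Gamma$, because $\Gamma$ is perfect. In addition, inertia at $\fkq_0$ now acts on $\ov T:=T/pT$ through a group of scalars which contains $\zeta$ and an element of order $>2$.

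There are infinitely many choices of $\fkq_0$, and the remaining twists will be unramified at $\fkq_0$. So it suffices to find one suitable character after this replacement. Note that $\ov T{}^c\simeq\ov T{}^*$, where $\ov T{}^*:=\ov T{}^\vee(1)$.

\subsection{Selmer structures}
Let $\chi$ be admissible of order dividing $p$, and locally trivial above $p$. We extend the coefficients so that they contain the $p$th roots of unity and so that $\log_\beta$ is defined. The reduction of $T\otimes\chi$ is still $\ov T$, with scalars extended.

For $v\nmid p$ put $\Lambda_v:=H^1(F_v,N\otimes\chi)$, which is zero by \eqref{eq:loc}. For $v\mid p$ let $\Lambda_v$ be the kernel of $\log_\beta$ on $H^1_f(F_v,N\otimes\chi)$. Let $\CF_{\chi,v}\subset H^1(F_v,\ov T)$ be the image of the preimage of $\Lambda_v$ in $H^1(F_v,T\otimes\chi)$. These subspaces commute with extension of coefficients. The Selmer group of $T\otimes\chi$ defined by the $\Lambda_v$ is saturated, so its reduction injects into $H^1_{\CF_\chi}(F,\ov T)$. It is therefore enough to find $\chi$ with
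\begin{equation}\label{eq:goal}
 H^1_{\CF_\chi}(F,\ov T)=0 .
\end{equation}

Since $H^0(F_v,N\otimes\chi)=0$ for all finite $v$, we have
\[
 \dim\CF_{\chi,v}=\dim\Lambda_v+\dim H^0(F_v,\ov T).
\]
The sum of the $\dim\Lambda_v$ is $2n-1$, and $H^0(\BC,\ov T)$ has dimension $2n$. Writing $\CF_\chi^*$ for the dual structure, the Greenberg--Wiles formula gives
\begin{equation}\label{eq:GW}
 \dim H^1_{\CF_\chi^*}(F,\ov T{}^*)=\dim H^1_{\CF_\chi}(F,\ov T)+1 .
\end{equation}

\begin{lemma}\label{l:trans}
Let $v\nmid p$ be a place at which $T$ is unramified. If $\chi$ is unramified at $v$, then $\CF_{\chi,v}=H^1_\ur(F_v,\ov T)$. Otherwise $\CF_{\chi,v}\cap H^1_\ur(F_v,\ov T)=0$.
\end{lemma}

\begin{proof}
We may compute over $W(\BF)[\zeta_p]$, with uniformizer $\varpi=\zeta_p-1$. Put $J:=(N/T)\otimes\chi$. The space $\CF_{\chi,v}$ consists of the classes of the cocycles $g\mapsto gu-u$, where $u\in J$ and $\varpi u$ is Galois-invariant. If $\chi$ is unramified, so are these classes, and the dimensions agree. Otherwise some element $g$ of inertia acts on $J$ by $\zeta_p$. Then $gu-u=\varpi u$. If this vanishes, then $u\in\ov T$ and the cocycle is a coboundary.
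\end{proof}

\begin{proposition}\label{p:lower}
If $H^1_{\CF_\chi}(F,\ov T)\neq0$, there is an admissible $\chi'$ of order $p$, locally trivial above $p$ and at $\fkq_0$, such that
\[
 \dim H^1_{\CF_{\chi\chi'}}(F,\ov T)<\dim H^1_{\CF_\chi}(F,\ov T).
\]
\end{proposition}

\begin{proof}
Let $S'$ be a finite set of primes of $F$, stable under conjugation, containing those above $p$ and those at which $T$ or $\chi$ ramifies. Let $F'$ be obtained from $F(\mu_p)$ by adjoining the $p$th roots of all elements of $F^\times$ whose valuations outside $S'$ are divisible by $p$. This is a finite solvable extension of $F$. Let $F''$ be the composite of $F'$ and the field cut out by $\ov T$. Then
\[
 \Gal(F''/F)\subset\GL(\ov T)\times\Gal(F'/F).
\]
This group contains $\Gamma\times1$, since $\Gamma$ is perfect. It also contains $(z,1)$ for every scalar $z$ coming from inertia at $\fkq_0$, since that inertia group acts on $F'$ through a $p$-group.

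We draw three consequences. First, some $g_0\in G_{F'}$ acts on $\ov T$ by $\zeta^{-1}\gamma$, and its coinvariants on $\ov T$ and on $\ov T{}^*$ are lines. Second, $\ov T\not\simeq\ov T{}^*$, because $(z,1)$ acts on them by $z$ and $z^{-1}$. Third, $H^1(\Gal(F''/F),R)=0$ for $R\in\{\ov T,\ov T{}^*\}$, because $(z,1)$ is central. As $\ov T$ and $\ov T{}^*$ are absolutely irreducible, the last two facts show that restriction gives an injection
\begin{equation}\label{eq:inj}
 \bigoplus_{R\in\{\ov T,\ov T{}^*\}}H^1(F,R)\otimes R^\vee\hookrightarrow\Hom(G_{F''},\BF).
\end{equation}

Choose a non-zero $\kappa_0\in H^1_{\CF_\chi}(F,\ov T)$. By \eqref{eq:GW} there are independent $\kappa_1,\kappa_2\in H^1_{\CF_\chi^*}(F,\ov T{}^*)$. Their conjugates $\kappa_3:=\kappa_1^c$ and $\kappa_4:=\kappa_2^c$ are independent classes in $H^1(F,\ov T)$. For $g\in G_{F''}$, let $l_i(g)\in\BF$ be the image of $\kappa_i(gg_0)$ in the line of $g_0$-coinvariants. The $l_i$ are affine functions on a finite $\BF_p$-vector space quotient of $G_{F''}$. By \eqref{eq:inj}, the linear part of $l_0$ is non-zero, and the linear parts of $l_1,\dots,l_4$ are independent. So
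\[
 l_0\cdot(l_1l_4-l_2l_3)
\]
is a non-zero polynomial of degree $3<p$. It is therefore non-zero at some $g$.

By Chebotarev's theorem, choose a split prime $\fkq\notin S'$ whose Frobenius is $gg_0$ in the extension of $F''$ cut out by the $\kappa_i$. Then $\kappa_0$ has non-zero localization at $\fkq$. The localization of a class at $\fkq^c$ is that of its conjugate at $\fkq$. Hence the map
\begin{equation}\label{eq:surj}
 H^1_{\CF_\chi^*}(F,\ov T{}^*)\longrightarrow H^1_\ur(F_\fkq,\ov T{}^*)\oplus H^1_\ur(F_{\fkq^c},\ov T{}^*),
\end{equation}
whose target has dimension two, is surjective.

The prime $\fkq$ splits completely in $F'$. By class field theory, there is a character $\mu$ of order $p$ which is ramified exactly at $\fkq$ and locally trivial on $S'$. Put $\chi':=\mu/\mu^c$. By Lemma \ref{l:trans}, the structures $\CF_{\chi\chi'}$ and $\CF_\chi$ agree away from $\fkq$ and $\fkq^c$.

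By Poitou--Tate duality and \eqref{eq:surj}, removing the local conditions at $\fkq$ and $\fkq^c$ does not enlarge $H^1_{\CF_\chi}(F,\ov T)$. Therefore $H^1_{\CF_{\chi\chi'}}(F,\ov T)\subset H^1_{\CF_\chi}(F,\ov T)$. By Lemma \ref{l:trans} the smaller group does not contain $\kappa_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Start with $\chi=1$ and apply Proposition \ref{p:lower} until \eqref{eq:goal} holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Put $n=2j+1$. By \cite{NT2}, $\mathrm{Sym}^{n-1}g$ is cuspidal automorphic. Let $\Pi$ be its base change to $F$, twisted by $\psi_0$. Then $w=6$ and the $c_i$ are the numbers $2+15i$ with $|i|\leq j$. So the conditions on the weights hold.

We compute the root number over $\BQ$. At infinity, each $c_i$ with $|c_i|>w$ contributes $-1$, and $c_0=2$ contributes $+1$; the product is $(-1)^{2j}=1$. Since $\Delta$ has level one, a prime $\ell$ contributes $\eta_\ell(-1)$, and the product of these is $\eta_\infty(-1)=-1$. So the root number is $-1$.

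For almost all $p$, the image of $G_\BQ$ on the reduction of $A_\Delta\oplus A_g$ contains $\SL_2(\BF_p)^2$ \cite{Ri1}, and the field of values of $\psi_0$ is unramified at $p$. For $p>\max(n,3)$, let $\Gamma$ be the image of $\SL_2(\BF_p)^2$ in the representation $\mathrm{Std}\otimes\mathrm{Sym}^{n-1}$. It is perfect and absolutely irreducible. Let $\gamma$ be the image of the pair formed by $\mathrm{diag}(2,1/2)$ and a non-trivial unipotent element. Its eigenspace for the eigenvalue $2$ is a line. So (LI) holds.
\end{proof}

\end{document}
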